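\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Simulation in $n^{3-2^{-O(\log^{*}n)}}$ Time\\ and Online Matrix--Vector Multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The simulation preorder of a Kripke structure with $n$ states is obtained by solving a reachability game in which two players move one token each. Cairo and Rizzi showed that, on acyclic structures, this problem has the complexity of boolean matrix multiplication. On dense cyclic structures, the published algorithms take essentially cubic time.

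We give a deterministic algorithm for the cyclic case that runs in $O(n^{3-\eps(n)})$ time, where $\eps(n)=2^{-O(\log^{*}n)}$. It solves every two-tokens reachability game, and it also returns the canonical certificate of the solution. The bound is not truly subcubic, since $\eps(n)$ tends to zero, but $1/\eps(n)$ grows more slowly than any fixed iterate of the logarithm.

The main tool is a deterministic data structure that multiplies a preprocessed $n\times n$ integer matrix by a vector in $O(n^{2-\eps(n)})$ worst-case time. It repeatedly replaces multilinear forms by forms with more and shorter arguments, until their values can be tabulated. Several arguments share the same polynomial variables at different scales, so the number of arguments can grow exponentially in one round, and $O(\log^{*}n)$ rounds suffice.
\end{abstract}
\clearpage

\section{Introduction}

A Kripke structure is a directed graph whose vertices, called states, carry labels. A \emph{simulation} is a relation between equally labeled states with the following property: if $s$ is related to $t$, then each successor of $s$ is related to some successor of $t$. The union of all simulations is the \emph{simulation preorder}. Model checkers compute it in order to shrink a system before verifying temporal formulas on it~\cite{BG03}.

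This paper is about the worst-case time needed to compute the preorder of an explicitly given structure. Cairo and Rizzi~\cite{CR16} determined this time, in terms of matrix multiplication, for structures without cycles. Here we give a faster algorithm for arbitrary structures.

\paragraph{Motivation.}
For $n$ states and $m\geq n$ transitions, the preorder can be computed in $O(nm)$ time by the algorithms of Henzinger, Henzinger and Kopke~\cite{HHK95} and of Bloom and Paige~\cite{BP95}. Later algorithms~\cite{GPP03,RT07,Cec17} are more efficient when many states are equivalent, but they remain cubic in the worst case. On sparse inputs, a quadratic lower bound holds under the Strong Exponential Time Hypothesis~\cite{GM24}.

For dense inputs, the closest earlier work is~\cite{CR16}. It shows that simulation is at least as hard as boolean matrix multiplication, and it solves the acyclic case in $n^{\omega+o(1)}$ time, where $\omega$ is the matrix multiplication exponent. For the cyclic case, it gives a canonical certificate of size $O(n^{2})$ that can be checked in $n^{(3+\omega)/2+o(1)}$ time. However, finding the preorder or its certificate still takes $O(n^{3})$ time there. We know of no published algorithm that improves on this by more than a polylogarithmic factor.

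Two related cubic barriers have recently been broken. Alman and Vassilevska Williams~\cite{AV26} solved all-pairs shortest paths in truly subcubic time. A note of Jin~\cite{Jin26} does the same for NFA acceptance~\cite{BGKL24}, which is essentially the special case of our games where one token moves along a path. Both algorithms collect many products into batches and pass them to fast matrix multiplication. In a cyclic simulation game, a product may become known only after the previous one has been computed, and it is unclear how to form such batches.

\paragraph{Simulation as online multiplication.}
We work with the \emph{two-tokens reachability games} (2TRGs) of~\cite{CR16}, which include simulation games. They are solved by a backward search, whose expensive part is to notice when a configuration has its first, or its last, successor settled. We detect these events from counts of successors. The counts are refreshed from time to time by multiplying a block of an adjacency matrix by a $0/1$ vector.

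The matrix is fixed, while the vectors arrive one at a time. This is the \emph{online matrix--vector multiplication} problem (OMv). The OMv conjecture~\cite{HKNS15} states that $n$ such boolean products cannot be computed in $O(n^{3-\eps})$ total time for any constant $\eps>0$, and it is not affected by~\cite{AV26,Jin26}. Table lookups save logarithmic factors~\cite{ADKF70,Wil07}. The randomized algorithm of Larsen and Williams~\cite{LW17} saves a factor $2^{\Omega(\sqrt{\log n})}$, in amortized time, over the boolean semiring.

\paragraph{Summary of contributions.}
Our main result is a deterministic algorithm that computes the simulation preorder of any $n$-state Kripke structure in time
\[
O\bigl(n^{3-\eps(n)}\bigr),\qquad\eps(n)=2^{-O(\log^{*}n)}.
\]
Within the same time, it solves any 2TRG on two $n$-vertex graphs and computes the certificate of~\cite{CR16}. The factor saved is eventually larger than $n^{1/\log\log n}$, than $n^{1/\log\log\log n}$, and so on. We do not reach a constant $\eps$, so we fall short of a truly subcubic algorithm. The hidden constants are very large, and the result is of theoretical interest only.

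The saving comes from a deterministic data structure for OMv over the integers, with $O(n^{2-\eps(n)})$ worst-case time per vector. We view the rows of the matrix as forms that must all be evaluated at the same point. A batch of forms with $k$ arguments of length $2^{h}$ is translated into a slightly larger batch of forms with $kq$ arguments of length $2^{O(h/q)}$. The wanted values appear as coefficients of a polynomial. This polynomial also contains error terms, but they are confined to a small set of monomials that we leave unused. Done separately for each argument, the translation would need batches of size $2^{O(kh\log q)}$. We let $\log q$ arguments use the same variables at different scales, which lowers the size to $2^{O(kh)}$ even for $q\approx2^{k}$. After $O(\log^{*}n)$ translations, a whole query fits in a machine word and is answered from a table.

Several ingredients come from earlier work. We split a product according to which kind of factor is in the majority, as Babai, G\'al, Kimmel and Lokam~\cite{BGKL03} do for the generalized addressing function, and as in the lemma of Croot, Lev and Pach~\cite{CLP17}. Our words with few agreements form a design in the sense of Nisan and Wigderson~\cite{NW94}. Shrinking an evaluation problem repeatedly until it can be tabulated is the strategy of Kedlaya and Umans~\cite{KU11}, and our coefficient ring is that of Sch\"onhage and Strassen~\cite{SS71}. Periodic rebuilding and witness listing are standard tools; see~\cite{HP25} for other reductions to OMv.

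\paragraph{Paper organization.}
Section~\ref{sec:games} recalls two-tokens games and their relation to simulation. Section~\ref{sec:thin} reduces these games to online products with thin matrices (Theorem~\ref{thm:reduction}). Section~\ref{sec:split} gives the translation of multilinear forms (Theorem~\ref{thm:split}). Section~\ref{sec:cyclic} iterates it, obtaining the data structure (Theorem~\ref{thm:thin}) and the algorithm for the cyclic case (Theorem~\ref{thm:main}). Some routine estimates are in the appendices.

All algorithms are deterministic and run on a word RAM with $O(\log n)$-bit words. Logarithms are in base~$2$, and $\log^{*}x$ is the number of times the logarithm must be applied to $x$ to get a value at most~$1$.

\section{Two-tokens and simulation games}\label{sec:games}

The notions in this section are those of~\cite{CR16}.

\begin{defn}[Two-tokens reachability game]
Let $G_{0}=(V_{0},E_{0})$ and $G_{1}=(V_{1},E_{1})$ be directed graphs. A \emph{configuration} is a triple $\langle P,u,v\rangle$ with $P\in\{0,1\}$, $u\in V_{P}$ and $v\in V_{1-P}$. It is \emph{controlled} by player $P$, and its \emph{successors} are the configurations $\langle1-P,v,u'\rangle$ with $(u,u')\in E_{P}$. A \emph{2TRG} of \emph{order} $|V_{0}|\times|V_{1}|$ is given by the two graphs and a partition $(\cF^{0},\cF^{1})$ of the configurations. At each turn, the controlling player either moves to a successor or stops. Player $Q$ wins if the play stops in $\cF^{Q}$. Nobody wins an infinite play.
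\end{defn}

\begin{defn}[Canonical progress measure]\label{def:measure}
Fix a player $Q$, and let $\cW_{<0}=\emptyset$. A configuration $\sigma$ belongs to $\cW_{<i+1}$ if either
\begin{itemize}
\item $Q$ controls $\sigma$, and $\sigma\in\cF^{Q}$ or some successor of $\sigma$ is in $\cW_{<i}$; or
\item $1-Q$ controls $\sigma$, $\sigma\in\cF^{Q}$, and all successors of $\sigma$ are in $\cW_{<i}$.
\end{itemize}
The \emph{measure} $r^{Q}(\sigma)$ is the least $i$ with $\sigma\in\cW_{<i+1}$, or $\infty$ if there is none.
\end{defn}

\begin{prop}[{\cite[Proposition~4 and Appendices~A and~B]{CR16}}]\label{prop:known}
The following hold.
\begin{enumerate}[label=(\alph*)]
\item Player $Q$ can force a win from $\sigma$ if and only if $r^{Q}(\sigma)<\infty$.
\item Given a Kripke structure with graph $G$ and labeling $L$, take $G_{0}=G_{1}=G$ and $\cF^{1}=\{\langle0,s,t\rangle\mid L(s)=L(t)\}$. Then $t$ simulates $s$ if and only if $r^{0}(\langle0,s,t\rangle)=\infty$.
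\end{enumerate}
\end{prop}

The function $r^{Q}$ is also the canonical certificate of~\cite{CR16}. Our task is to compute it.

\section{Games via thin products}\label{sec:thin}

In this section, $b$ is a positive integer with $b^{4}\leq n$. Adding isolated vertices if needed, we assume that graphs have exactly $n$ vertices.

\begin{defn}[Thin products]
We say that \emph{thin products have complexity} $(\Pi,\tau)$, where $\tau\geq1$, if every $0/1$ matrix with $n$ rows and at most $b^{4}$ columns can be preprocessed in time $\Pi$, so that its product over the integers with any $0/1$ vector then takes time $\tau n$.
\end{defn}

\begin{defn}[Census]
Let $\mathbf{E}$ be an $n\times n$ $0/1$ matrix. Let $Z$ be a set that initially contains all the columns and undergoes deletions. A \emph{census of width} $w$ for $(\mathbf{E},Z)$ cuts the columns into $\lceil n/w\rceil$ \emph{blocks} of at most $w$ columns. For each block, it stores a list of fewer than $b$ deleted columns, called \emph{pending}. For each row and block, it stores the \emph{count} of the ones of that row in the columns of the block that are in $Z$ or pending.
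\end{defn}

In the next two lemmas, we assume that thin products have complexity $(\Pi,\tau)$ and that all the blocks involved have been preprocessed.

\begin{lem}[Maintaining a census]\label{lem:census}
A census of width $b^{2}$ or $b^{4}$ can be initialized and maintained in $O(\tau n^{2}/b)$ total time. With a census of width $b^{2}$, given a row $u$, the set $\{v\in Z\mid\mathbf{E}[u,v]=1\}$ can be listed in $O(n/b+b^{2}d)$ time, where $d$ is its size.
\end{lem}

\begin{proof}
To \emph{refresh} a block, multiply it by the indicator vector of its columns in $Z$, store the resulting counts, and empty the pending list. Refresh each block at the start, and again whenever its pending list reaches length $b$. There are $O(n/b)$ refreshes, each taking $O(\tau n)$ time.

To list the set for row $u$, subtract from each count of $u$ the contribution of the pending columns. This takes $O(b)$ time for each of the $O(n/b^{2})$ blocks. At most $d$ blocks are left with a nonzero count, and we scan them.
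\end{proof}

\begin{lem}[First and last successors]\label{lem:events}
Let $G$ be a directed graph whose vertices are marked online, one at a time. In $O(\tau n^{2}/b)$ total time we can report, after each marking,
\begin{enumerate}[label=(\alph*)]
\item the vertices that have just acquired their first marked successor, and
\item the vertices that have just lost their last unmarked successor.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathbf{E}$ be the adjacency matrix of $G$.

(a) Let $Y$ be the set of vertices without a marked successor, and keep a census of width $b^{2}$ for $(\mathbf{E}^{\mathsf{T}},Y)$. When a vertex is marked, list its predecessors in $Y$, report them, and delete them from $Y$. There are at most $n$ lists, of total size at most $n$. They take $O(n^{2}/b+b^{2}n)=O(n^{2}/b)$ time.

(b) Let $Z$ be the set of unmarked vertices, and keep censuses of widths $b^{2}$ and $b^{4}$ for $(\mathbf{E},Z)$. Let $d(u)$ be the number of successors of $u$ in $Z$, and let $\tilde{d}(u)$ be the sum of the counts of $u$ in the wider census. We update all these sums in $O(n)$ time per refresh. Putting $\Delta=b\lceil n/b^{4}\rceil\leq2n/b^{3}$, we have
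\[
d(u)\leq\tilde{d}(u)\leq d(u)+\Delta.
\]
A vertex $u$ becomes \emph{watched} as soon as $\tilde{d}(u)\leq\Delta$. This is tested at the start and after each refresh of the wider census. At that moment, we list the successors of $u$ in $Z$, attach $u$ to each of them, and start an exact counter for $d(u)$.

When a vertex is marked, first decrement the counters of the vertices attached to it, reporting those that reach zero. Then update both censuses and handle the newly watched vertices, reporting those whose list is empty. Every vertex still unwatched has $d(u)>0$, so no event is missed. Vertices without successors are watched from the start and never reported. Each vertex is listed once, in $O(n/b+b^{2}\Delta)=O(n/b)$ time, and its counter is decremented at most $\Delta$ times.
\end{proof}

\begin{thm}\label{thm:reduction}
If thin products have complexity $(\Pi,\tau)$, then the measures $r^{0}$ and $r^{1}$ of a 2TRG of order $n\times n$ can be computed in $O(n\Pi+\tau n^{3}/b)$ time.
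\end{thm}

\begin{proof}
Preprocess the blocks of both widths of the two adjacency matrices and of their transposes, in $O(n\Pi)$ time. Fix $Q$. For each $P\in\{0,1\}$ and $v\in V_{1-P}$, run an instance $(P,v)$ of Lemma~\ref{lem:events} on $G_{P}$. All $2n$ instances share the preprocessed blocks. To \emph{settle} a configuration $\langle1-P,v,u'\rangle$ means to mark $u'$ in the instance $(P,v)$. The marked successors of $u$ in this instance thus correspond to the settled successors of $\langle P,u,v\rangle$.

The configurations of measure $0$ are found directly in $O(n^{2})$ time. In stage $i=0,1,\dots$ we settle those of measure $i$, stopping when there are none. By Definition~\ref{def:measure}, a configuration controlled by $Q$ has measure $i+1$ exactly when it is outside $\cF^{Q}$ and it acquires its first settled successor in stage $i$. A configuration controlled by $1-Q$ has measure $i+1$ exactly when it is in $\cF^{Q}$ and it loses its last unsettled successor in stage $i$. Hence the reports of stage $i$ identify the configurations of measure $i+1$. Each instance takes $O(\tau n^{2}/b)$ time.
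\end{proof}

\section{Splitting multilinear forms}\label{sec:split}

We compute in the ring $R=\mathbb{Z}/(2^{\Lambda/2}+1)$, where $\Lambda\geq2$ is a power of two chosen in Section~\ref{sec:cyclic}. An \emph{operation} is a word operation or an arithmetic operation in $R$. For $U$ dividing $\Lambda$, let $\zeta_{U}=2^{\Lambda/U}$ and $\Omega_{U}=\{\zeta_{U}^{e}\mid0\leq e<U\}$.

Sending $\exp(2\pi\sqrt{-1}/\Lambda)$ to $2$ makes $R$ a homomorphic image of $\mathbb{Z}[1/2,\exp(2\pi\sqrt{-1}/\Lambda)]$. Two facts about complex roots of unity therefore hold in $R$. The first is Lagrange interpolation: for $q$ dividing $\Lambda$ and $0\leq d<q$,
\begin{equation}\label{eq:lagrange}
s^{d}=\frac{1}{q}\sum_{w\in\Omega_{q}}w^{d+1}\prod_{y\in\Omega_{q}\setminus\{w\}}(s-y).
\end{equation}
The second is Fourier inversion: an element of $R[t_{1},\dots,t_{d}]/(t_{1}^{U}-1,\dots,t_{d}^{U}-1)$ is recovered from its $M=U^{d}$ values on $\Omega_{U}^{d}$ by a fast Fourier transform with at most $3M\log M$ arithmetic steps.

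\begin{defn}[Forms and translations]
A \emph{form of type} $(k,h)$ is a multilinear map $F\colon(R^{2^{h}})^{k}\to R$, given by its $2^{kh}$ coefficients. A \emph{query of type} $(k,h)$ is a tuple $x=(x^{1},\dots,x^{k})$ of vectors in $\{0,1\}^{2^{h}}$. A \emph{translation} from type $(k,h)$ to type $(k',h')$ consists of integers $1\leq N\leq M$ and of
\begin{enumerate}[label=(\arabic*)]
\item an algorithm that maps $N$ forms $F_{1},\dots,F_{N}$ of type $(k,h)$ to $M$ forms $F'_{1},\dots,F'_{M}$ of type $(k',h')$;
\item an algorithm that maps a query $x$ of type $(k,h)$ to $M$ queries $\xi_{1},\dots,\xi_{M}$ of type $(k',h')$, without access to the forms;
\item a fixed straight-line program over $R$, with at most $3M\log M$ steps, that computes $F_{1}(x),\dots,F_{N}(x)$ from $F'_{1}(\xi_{1}),\dots,F'_{M}(\xi_{M})$.
\end{enumerate}
Its \emph{stretch} is $M/N$. It has \emph{cost} $S$ if $M\leq S$, and $S$ operations suffice to run either algorithm or to write down the program.
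\end{defn}

\begin{lem}[Composing translations]\label{lem:compose}
Suppose that a translation of cost $S_{1}$ ends in the type where a translation of cost $S_{2}$ starts. Then they compose to a translation of cost $O(S_{1}S_{2})$, whose stretch is the product of the two stretches.
\end{lem}

\begin{proof}
Let the sizes be $N_{1}\leq M_{1}$ and $N_{2}\leq M_{2}$. Cut $N_{1}N_{2}$ forms into $N_{2}$ batches, and apply the first translation to each. For each $z\leq M_{1}$, the $z$-th new forms of the $N_{2}$ batches must all be evaluated at the same query $\xi_{z}$, so the second translation applies to them. This gives $M_{1}M_{2}$ forms. The two programs are run in reverse order, with at most $M_{1}\cdot3M_{2}\log M_{2}+N_{2}\cdot3M_{1}\log M_{1}\leq3M_{1}M_{2}\log(M_{1}M_{2})$ steps. The cost is $O(N_{2}S_{1}+M_{1}S_{2})$.
\end{proof}

The following theorem is the core of the paper, and its proof takes up the remainder of the section.

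\begin{thm}[Splitting]\label{thm:split}
Let $k\geq1$ and $h\geq2$, and let $q$ be a power of two with
\[
8\leq q\leq\min\{2^{k+2},\,h/\log h\}\qquad\text{and}\qquad q^{5}\leq\Lambda.
\]
There is a translation from type $(k,h)$ to type $(kq,\lfloor2^{11}h/q\rfloor)$ with cost $2^{O(kh)}$ and stretch at most $(1-2^{-h})^{-k}$.
\end{thm}

Let $\mu$ be the least multiple of $q/8$ that is at least $128h$, so that $\mu\leq129h$. Cut the \emph{positions} $1,\dots,\mu$ into $\gamma=8\mu/q$ \emph{groups} of $q/8$ positions. We index the $2^{h}$ coordinates of each argument by \emph{words} $\ell=(\ell_{1},\dots,\ell_{\mu})\in\{1,\dots,512\}^{\mu}$, chosen so that
\begin{equation}\label{eq:design}
\text{two distinct words agree in at most }\mu/64\text{ positions.}
\end{equation}
Such words can be found greedily (Appendix~\ref{apx:cost}).

Put $J=\log q$ and $U=q^{5}$. Cut the arguments $1,\dots,k$ into $\lceil k/J\rceil$ \emph{tracks} of at most $J$ consecutive arguments. If $j$ arguments precede argument $i$ in its track, the \emph{unit} of $i$ is $u_{i}=16^{j}$. Since $16^{J}=q^{4}$, the number $qu_{i}$ divides $U$.

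Each track has its own $512\mu$ variables, one for each position $p$ and letter $a$. We write $t_{i,p,a}$ for this variable in the track of argument $i$. Thus $t_{i,p,a}$ and $t_{i',p,a}$ are the \emph{same} variable when $i$ and $i'$ share a track. Argument $i$ uses it through the power
\[
s_{i,p,a}=t_{i,p,a}^{u_{i}}.
\]
Let $\cA$ be the polynomial ring over $R$ in all the variables, modulo $t^{U}-1$ for each variable $t$. It has a basis of monomials $t^{X}$, where the \emph{exponent} $X$ assigns a number in $\{0,\dots,U-1\}$ to each variable. We write $X_{i,p,a}$ for the number assigned to $t_{i,p,a}$. Let $M$ be the number of exponents. Since $J\leq k+2$,
\begin{equation}\label{eq:size}
\log M=5J\cdot512\mu\cdot\lceil k/J\rceil=O\bigl(h(k+J)\bigr)=O(kh).
\end{equation}

\begin{defn}[Low and good exponents]
Let $i$ be an argument, $\ell$ a word, and $0<\theta<1$. An exponent $X$ is \emph{$(i,\ell,\theta)$-low} if
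\[
\bigl(X_{i,p,\ell_{p}}\bmod qu_{i}\bigr)<\theta\,qu_{i}
\]
holds for all but at most $\mu/16$ positions $p$. Let $\cK_{i,\ell}(\theta)$ be the $R$-span of the monomials with such exponents, and let $\cK=\sum_{i,\ell}\cK_{i,\ell}(7/8)$. An exponent is \emph{good} if it is not $(i,\ell,7/8)$-low for any $i$ and $\ell$. Let $N$ be the number of good exponents.
\end{defn}

The values of the $N$ forms will be placed at the good exponents. All error terms will fall in $\cK$, whose elements have coefficient zero there.

\begin{lem}[Counting good exponents]\label{lem:good}
We have $N\geq(1-2^{-h})^{k}M$.
\end{lem}

\begin{proof}
Choose $X$ uniformly at random, and fix $i$ and $\ell$. The $\mu$ residues $X_{i,p,\ell_{p}}\bmod qu_{i}$ are independent and uniform, so each is at least $\frac{7}{8}qu_{i}$ with probability $1/8$. By the Chernoff bound, this happens at most $\mu/16$ times with probability at most $e^{-\mu/64}\leq e^{-2h}$. Hence the probability that $X$ is low for some argument of a given track and some word is at most $J2^{h}e^{-2h}\leq2^{-h}$, using $J\leq\log h$. There are at most $k$ tracks, and they involve disjoint variables.
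\end{proof}

We now encode an argument $x\in\{0,1\}^{2^{h}}$ by polynomials. For $y\in\Omega_{q}$ and a set $C$ of groups, define
\[
\psi_{i,\ell,y,C}=\prod_{p\in\bigcup C}(s_{i,p,\ell_{p}}-y),\qquad\qquad\phi_{i,y,C}(x)=\sum_{\ell}x_{\ell}\,\psi_{i,\ell,y,C}.
\]
Also put $\phi_{i,y,*}(x)=1$. A \emph{choice} $A$ assigns to every $y\in\Omega_{q}$ either a set of groups or the symbol $*$, and we write
\[
\phi_{i,A}(x)=\prod_{y\in\Omega_{q}}\phi_{i,y,A(y)}(x).
\]
The next lemma recovers multiplication by a single coordinate $x_{\ell}$ from these products, up to low monomials.

\begin{lem}[Extracting one coordinate]\label{lem:one}
For every argument $i$, word $\ell$ and choice $A$, there is an $R$-linear map $T_{i,\ell,A}\colon\cA\to\cA$ such that, for all $W\in\cA$ and $x\in\{0,1\}^{2^{h}}$,
\[
\sum_{A}\phi_{i,A}(x)\,T_{i,\ell,A}(W)\;\in\;x_{\ell}W+\cK_{i,\ell}(3/4).
\]
\end{lem}

\begin{proof}
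Fix $i$ and $\ell$, and write $s_{p}=s_{i,p,\ell_{p}}$. We first work with polynomials in the $s_{i,p,a}$, treated as indeterminates. For $w\in\Omega_{q}^{\mu}$, let
\[
\delta_{w}=\prod_{p=1}^{\mu}\;\prod_{y\in\Omega_{q}\setminus\{w_{p}\}}(s_{p}-y).
\]
Fix $w$. For $y\in\Omega_{q}$, let $C_{y}$ be the set of groups that contain no position $p$ with $w_{p}=y$. Abbreviate $\psi_{y}=\psi_{i,\ell,y,C_{y}}$ and $\phi_{y}=\phi_{i,y,C_{y}}(x)$. Then
\[
\delta_{w}=g_{w}\prod_{y\in\Omega_{q}}\psi_{y},
\]
where $g_{w}$ is the product of the factors $s_{p}-y$ such that $y\neq w_{p}$ but $y=w_{p'}$ for another position $p'$ in the group of $p$. So $g_{w}$ has degree at most $q/8-1$ in each $s_{p}$. Define
\begin{equation}\label{eq:majority}
E_{w}(x)=g_{w}\sum_{\substack{I\subseteq\Omega_{q}\\ |I|>q/2}}\;\prod_{y\in I}\phi_{y}\prod_{y\notin I}(\psi_{y}-\phi_{y}).
\end{equation}
Multiplying out the differences gives $E_{w}(x)=\sum_{A}e_{w,A}\,\phi_{i,A}(x)$, with polynomials $e_{w,A}$ that do not depend on $x$.

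We claim that every monomial of $E_{w}(x)-x_{\ell}\delta_{w}$ has degree at most $3q/4-1$ in $s_{p}$, for all but at most $\mu/16$ positions $p$. Let
\[
\eta_{y}=\phi_{y}-x_{\ell}\psi_{y}=\sum_{\ell'\neq\ell}x_{\ell'}\,\psi_{i,\ell',y,C_{y}}.
\]
If $x_{\ell}=0$, then $\phi_{y}=\eta_{y}$, so each term of~\eqref{eq:majority} has more than $q/2$ factors $\eta_{y}$. If $x_{\ell}=1$, then $\psi_{y}-\phi_{y}=-\eta_{y}$. Summing over all sets $I$ in~\eqref{eq:majority} would give exactly $\delta_{w}$. So $\delta_{w}-E_{w}(x)$ is the sum over $|I|\leq q/2$, and each of its terms has at least $q/2$ factors $\eta_{y}$. In both cases, $E_{w}(x)-x_{\ell}\delta_{w}$ is a linear combination of products
\[
g_{w}\prod_{y\in\Omega_{q}}\psi_{i,\ell(y),y,C_{y}}
\]
in which the word $\ell(y)$ differs from $\ell$ for at least $q/2$ values of $y$.

Take one such product, and fix exactly $q/2$ of these values. Let $a_{p}$ count how many of them have $\ell(y)_{p}=\ell_{p}$. By~\eqref{eq:design}, $\sum_{p}a_{p}\leq q\mu/128$, so $a_{p}\leq q/8$ for all but at most $\mu/16$ positions. The factor indexed by $y$ has degree at most one in $s_{p}$, and it does not involve $s_{p}$ unless $\ell(y)_{p}=\ell_{p}$. Hence, when $a_{p}\leq q/8$, the degree of the product in $s_{p}$ is at most $(q/8-1)+q/2+q/8=3q/4-1$. This proves the claim.

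It remains to define the maps on a monomial $t^{X}$. Let $d_{p}=\lfloor X_{i,p,\ell_{p}}/u_{i}\rfloor\bmod q$. Then $t^{X}=t^{X'}\prod_{p}s_{p}^{d_{p}}$, where $(X'_{i,p,\ell_{p}}\bmod qu_{i})<u_{i}$ for every $p$. By~\eqref{eq:lagrange},
\[
t^{X}=t^{X'}\sum_{w}\beta_{w}\delta_{w},\qquad\text{where }\beta_{w}=q^{-\mu}\prod_{p}w_{p}^{d_{p}+1}.
\]
Set $T_{i,\ell,A}(t^{X})=t^{X'}\sum_{w}\beta_{w}e_{w,A}$. Then
\[
\sum_{A}\phi_{i,A}(x)\,T_{i,\ell,A}(t^{X})-x_{\ell}t^{X}=t^{X'}\sum_{w}\beta_{w}\bigl(E_{w}(x)-x_{\ell}\delta_{w}\bigr).
\]
Consider a monomial on the right. By the claim, for all but at most $\mu/16$ positions $p$, the power of $t_{i,p,\ell_{p}}$ taken modulo $qu_{i}$ is less than $u_{i}+(3q/4-1)u_{i}=\frac{3}{4}qu_{i}$. Reducing powers modulo $U$ does not change this residue. So the monomial lies in $\cK_{i,\ell}(3/4)$.
\end{proof}

Arguments in the same track share their variables, so the error made for one of them gets multiplied by the polynomials of the others. The units are chosen so that this does no harm.

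\begin{lem}[Extracting one coordinate of each argument]\label{lem:all}
For all words $\ell^{1},\dots,\ell^{k}$, all $W\in\cA$ and all queries $x$,
\[
\sum_{A_{1},\dots,A_{k}}\Bigl(\prod_{i=1}^{k}\phi_{i,A_{i}}(x^{i})\Bigr)\,\bigl(T_{k,\ell^{k},A_{k}}\circ\dots\circ T_{1,\ell^{1},A_{1}}\bigr)(W)\;\in\;x_{\ell^{1}}^{1}\cdots x_{\ell^{k}}^{k}\,W+\cK.
\]
\end{lem}

\begin{proof}
Let $\Gamma_{i}$ be the sum on the left formed with the first $i$ arguments only, so that $\Gamma_{0}=W$. Fix $A_{1},\dots,A_{i-1}$, and apply Lemma~\ref{lem:one} to the sum over $A_{i}$. It shows that $\Gamma_{i}-x_{\ell^{i}}^{i}\Gamma_{i-1}$ is a sum of terms
\[
\kappa\cdot\prod_{j<i}\phi_{j,A_{j}}(x^{j})\qquad\text{with }\kappa\in\cK_{i,\ell^{i}}(3/4).
\]
Consider a variable in the track of $i$. If $j$ is in another track, $\phi_{j,A_{j}}$ does not involve it. If $j$ is in the same track, $\phi_{j,A_{j}}$ has degree at most $qu_{j}$ in it. So the degree of the product over $j<i$ in this variable is at most
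\[
qu_{i}\Bigl(\frac{1}{16}+\frac{1}{16^{2}}+\cdots\Bigr)<\frac{qu_{i}}{8}.
\]
A residue below $\frac{3}{4}qu_{i}$ therefore stays below $\frac{7}{8}qu_{i}$, and each term lies in $\cK_{i,\ell^{i}}(7/8)$. Thus $\Gamma_{i}\in x_{\ell^{i}}^{i}\Gamma_{i-1}+\cK$. Since $x_{\ell^{i}}^{i}$ is a scalar, the lemma follows by induction on $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Index the $N$ given forms by the good exponents $X$. Let $F_{X}[\ell^{1},\dots,\ell^{k}]$ be the coefficient of $x_{\ell^{1}}^{1}\cdots x_{\ell^{k}}^{k}$ in $F_{X}$. For choices $A_{1},\dots,A_{k}$, define the element of $\cA$
\[
B_{A_{1},\dots,A_{k}}=\sum_{\ell^{1},\dots,\ell^{k}}\bigl(T_{k,\ell^{k},A_{k}}\circ\dots\circ T_{1,\ell^{1},A_{1}}\bigr)\Bigl(\sum_{X\text{ good}}F_{X}[\ell^{1},\dots,\ell^{k}]\,t^{X}\Bigr),
\]
which does not depend on the query. By Lemma~\ref{lem:all},
\begin{equation}\label{eq:gamma}
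\Gamma(x):=\sum_{A_{1},\dots,A_{k}}B_{A_{1},\dots,A_{k}}\prod_{i=1}^{k}\prod_{y\in\Omega_{q}}\phi_{i,y,A_{i}(y)}(x^{i})\;\in\;\sum_{X\text{ good}}F_{X}(x)\,t^{X}+\cK.
\end{equation}
So, for good $X$, the coefficient of $t^{X}$ in $\Gamma(x)$ is $F_{X}(x)$. There are $M$ points $z$ that assign an element of $\Omega_{U}$ to every variable. Fourier inversion recovers all the coefficients of $\Gamma(x)$ from its values at these points, and this is the program of the translation. We now express each value as $F'_{z}(\xi_{z})$.

Fix $z$, $i$ and $y$. For a set $C$ of groups, substitute $z$ into $\phi_{i,y,C}(x^{i})$ and multiply out. As $-y\in\Omega_{U}$, the result is a sum of at most $2^{h+\mu}$ elements of $\Omega_{U}$. Let $\nu_{C,e}$ be the number of summands equal to $\zeta_{U}^{e}$. Let $\xi_{z}^{i,y}$ be the $0/1$ vector made of a constant coordinate $1$, followed by the $h+\mu+1$ binary digits of every $\nu_{C,e}$. The value of $\phi_{i,y,C}(x^{i})$ at $z$ is $\sum_{e}\nu_{C,e}\zeta_{U}^{e}$, a fixed $R$-linear function of $\xi_{z}^{i,y}$. The value of $\phi_{i,y,*}(x^{i})$ is the constant coordinate.

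Each term of~\eqref{eq:gamma} has exactly one factor for each pair $(i,y)$. Hence the value of $\Gamma(x)$ at $z$ is a multilinear form $F'_{z}$ in the $kq$ vectors $\xi_{z}^{i,y}$. The coefficients of $F'_{z}$ do not depend on $x$, and the vectors do not depend on the given forms.

The length of each vector is $1+2^{\gamma}U(h+\mu+1)$. Using $\gamma\leq1032h/q$, $U\leq h^{5}$ and $1\leq\log h\leq h/q$, its logarithm is at most
\[
\gamma+6\log h+9\leq1047\,h/q\leq\lfloor2^{11}h/q\rfloor.
\]
After padding with zeros, the new forms and queries have the required type. The stretch is bounded by Lemma~\ref{lem:good}. Evaluating the formulas above directly takes $2^{O(kh)}$ operations, as checked in Appendix~\ref{apx:cost}.
\end{proof}

\section{Cyclic case}\label{sec:cyclic}

A row of a matrix with $2^{H}$ columns is a form of type $(1,H)$. We apply Theorem~\ref{thm:split} repeatedly, always with the largest admissible $q$, until the arguments are very short.

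\begin{defn}[Schedule]
Let $H\geq16$ be an integer, and put $\lambda=2\log^{*}H+1$ and $h_{*}=2^{26}+12\lambda$. Start from $(k_{0},h_{0})=(1,H)$. While $h_{j}>h_{*}$, \emph{round} $j$ takes the largest power of two $q_{j}\leq\min\{2^{k_{j}+2},h_{j}/\log h_{j}\}$ and sets
\[
k_{j+1}=k_{j}q_{j},\qquad h_{j+1}=\lfloor2^{11}h_{j}/q_{j}\rfloor.
\]
\end{defn}

\begin{lem}[Length of the schedule]\label{lem:schedule}
The schedule has at most $\lambda$ rounds. Throughout, $q_{j}\geq8$, $1\leq h_{j}\leq2^{9}H$ and $k_{j}h_{j}\leq2^{11\lambda}H$.
\end{lem}

\begin{proof}
As long as the minimum is attained by $2^{k_{j}+2}$, the number of arguments grows exponentially in each round. After that, each round takes $h_{j}$ to $O(\log h_{j})$. The count is carried out in Appendix~\ref{apx:schedule}.
\end{proof}

\begin{thm}[Thin products]\label{thm:thin}
There is a constant $c$ with the following property. Let $H\geq16$ be an integer with $H\cdot2^{c\log^{*}H}\leq\log n$. Then an $n\times2^{H}$ matrix of $O(\log n)$-bit integers can be preprocessed in $O(n^{3/2})$ time, so that its product with any $0/1$ vector takes $n\cdot2^{H/16}\log^{O(1)}n$ time.
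\end{thm}

\begin{proof}
Let $\Lambda$ be the least power of two such that $\Lambda\geq(2^{9}H)^{5}$ and $2^{\Lambda/2}$ exceeds twice the sum of the absolute values of the entries of the matrix. Then a product is determined by its value in $R$. Moreover $\Lambda=\log^{O(1)}n$, so an operation takes $\log^{O(1)}n$ time.

By Lemma~\ref{lem:schedule}, Theorem~\ref{thm:split} applies in every round. Lemma~\ref{lem:compose} combines the rounds into one translation, of sizes $N\leq M$, from type $(1,H)$ to a type $(k,h)$ with $h\leq h_{*}$. The logarithm of its cost is $O(\lambda2^{11\lambda}H)$. Since $(1-\alpha)^{-1}\leq4^{\alpha}$ for $0\leq\alpha\leq1/2$, and $h_{j}>h_{*}$ in every round, its stretch satisfies
\[
\log(M/N)\leq\sum_{j}2k_{j}2^{-h_{j}}\leq2\lambda\cdot2^{11\lambda}H\cdot2^{-h_{*}}\leq H/16.
\]
A query of the final type consists of $k2^{h}\leq2^{11\lambda+h_{*}}H$ bits. The cost of the translation, the number of possible final queries, and the number of coefficients of a final form are thus all at most $2^{H\cdot2^{O(\log^{*}H)}}$. For a large enough $c$, each of them is at most $n^{1/10}$.

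To preprocess the matrix, cut its rows into $\lceil n/N\rceil\leq2n/N$ batches of $N$ rows, padding the last one with zeros. Translate each batch, and tabulate each of the $M$ resulting forms on all possible queries. This takes $n^{3/10}\log^{O(1)}n$ time per batch, hence $O(n^{3/2})$ in total.

Given a vector, compute the $M$ translated queries. This is done only once, because they are the same for all the batches. Each of them fits in a word. For each batch, read $M$ table entries and run the program of the translation. The number of operations is $O(n^{1/10}+(n/N)M\log n)=O(n2^{H/16}\log n)$.
\end{proof}

From now on, with $c$ as in Theorem~\ref{thm:thin}, let
\[
\eps(n)=\tfrac{1}{8}\cdot2^{-c\log^{*}n},
\]
and let $H$ be the largest multiple of $4$ that is at most $8\eps(n)\log n$. For all large $n$, this $H$ meets the hypotheses of Theorem~\ref{thm:thin}. Also, $2^{H/8}=\Theta(n^{\eps(n)})$, and $2^{H/16}$ eventually exceeds every fixed power of $\log n$.

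\begin{cor}[Online matrix--vector multiplication]
An $n\times n$ matrix of $O(\log n)$-bit integers can be preprocessed deterministically in $O(n^{5/2})$ time, so that its product with any vector of $O(\log n)$-bit integers takes $O(n^{2-\eps(n)})$ worst-case time.
\end{cor}

\begin{proof}
Cut the columns into $\lceil n/2^{H}\rceil$ blocks and apply Theorem~\ref{thm:thin} to each. Write the vector as a signed combination of $O(\log n)$ vectors with entries in $\{0,1\}$. The product takes $n^{2}2^{-15H/16}\log^{O(1)}n$ time.
\end{proof}

\begin{thm}\label{thm:main}
The simulation preorder of any Kripke structure with $n$ states can be computed deterministically in $O(n^{3-\eps(n)})$ time, where $\eps(n)=2^{-O(\log^{*}n)}$. The same holds for the winning sets and the canonical progress measures of any 2TRG of order at most $n\times n$.
\end{thm}

\begin{proof}
Take $b=2^{H/4}$, so that $b^{4}=2^{H}\leq n$. By Theorem~\ref{thm:thin}, padding narrower matrices with zeros, thin products have complexity $(\Pi,\tau)$ with $\Pi=O(n^{3/2})$ and $\tau=2^{H/16}\log^{O(1)}n=O(2^{H/8})$. Theorem~\ref{thm:reduction} then computes $r^{0}$ and $r^{1}$ in time
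\[
O\bigl(n^{5/2}+n^{3}\,2^{H/8}/2^{H/4}\bigr)=O\bigl(n^{3-\eps(n)}\bigr).
\]
The winning sets and the preorder are read off by Proposition~\ref{prop:known}.
\end{proof}

\begin{rem}
The loss $2^{O(\log^{*}n)}$ comes from the number of rounds, since each round multiplies $kh$ by a constant. We do not know how to make do with a bounded number of rounds. A truly subcubic algorithm for the cyclic case does not follow from our results.
\end{rem}

\appendix

\section{Cost of the splitting translation}\label{apx:cost}

\begin{proof}[Proof of Theorem~\ref{thm:split}, continued]
We first construct the words. Let $d=\lceil\mu/64\rceil\geq h$. The fraction of the strings in $\{1,\dots,512\}^{\mu}$ that agree with a given string in at least $d$ positions is at most
\[
\binom{\mu}{d}512^{-d}\leq\Bigl(\frac{e\mu}{512d}\Bigr)^{d}\leq(e/8)^{d}\leq2^{-h}.
\]
Repeatedly pick a remaining string, and discard all strings that agree with it in at least $d$ positions. This can be done $2^{h}$ times, and the words picked satisfy~\eqref{eq:design}. It takes $2^{O(h)}$ operations.

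Store an element of $\cA$ as its list of $M$ coefficients, where $M=2^{O(kh)}$ by~\eqref{eq:size}. A sum, a product, or an evaluation at all points then takes $M^{O(1)}$ operations. The good exponents are found by testing every exponent against every pair $(i,\ell)$.

For each pair $(i,\ell)$, there are $q^{\mu}\leq M$ vectors $w$. For each $w$, multiplying out the differences in~\eqref{eq:majority} gives at most $3^{q}\leq3^{h}$ terms. The number of choices is $(2^{\gamma}+1)^{q}\leq2^{8\mu+q}=2^{O(h)}$. So all the maps $T_{i,\ell,A}$ can be written down as $M\times M$ matrices in $2^{O(kh)}$ operations.

There are $2^{kh}$ tuples of words and $2^{O(kh)}$ tuples of choices, so the same bound covers all the elements $B_{A_{1},\dots,A_{k}}$ and their values. Each form $F'_{z}$ has at most $2^{2^{11}kh}$ coefficients, obtained by substituting the fixed linear functions into~\eqref{eq:gamma}. For a query, each number $\nu_{C,e}$ is found by enumerating at most $2^{h+\mu}$ summands, and there are $Mkq2^{\gamma}U=2^{O(kh)}$ such numbers. Finally, the Fourier transform can be written down in $M^{O(1)}$ operations.
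\end{proof}

\section{Length of the schedule}\label{apx:schedule}

\begin{proof}[Proof of Lemma~\ref{lem:schedule}, continued]
In every round, $h_{j}>2^{26}$ and $k_{j}\geq1$. Hence $8\leq q_{j}\leq h_{j}$ and $h_{j+1}\geq1$. Call round $j$ \emph{early} if $2^{k_{j}+2}\leq h_{j}/\log h_{j}$, and \emph{late} otherwise.

In a late round, $q_{j}>h_{j}/(2\log h_{j})$, so
\begin{equation}\label{eq:late}
h_{j+1}\leq2^{12}\log h_{j}<h_{j}.
\end{equation}
Since $k_{j}$ increases and $h/\log h$ is increasing in this range, a late round can only be followed by late rounds.

In an early round, $q_{j}=2^{k_{j}+2}$. Thus the early rounds have $q_{0}=8$, $q_{1}=2^{10}$, and $q_{j}\geq2^{11}$ for $j\geq2$. They multiply $h_{j}$ by at most $2^{8}$, $2$, and $1$, respectively. Together with~\eqref{eq:late}, this gives $h_{j}\leq2^{9}H\leq2^{H}$ for all $j$.

If round $j$ is early, then so are the previous ones, and each of them replaces $k$ by at least $2^{k}$. Hence $\log^{*}k_{j}\geq j$. On the other hand, $2^{k_{j}}\leq h_{j}\leq2^{H}$, so $j\leq\log^{*}H$. There are therefore at most $\log^{*}H+1$ early rounds.

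For the late rounds, put $\hat{h}_{j}=h_{j}/2^{13}\leq H$. A late round starts with $\hat{h}_{j}>2^{13}$, and by~\eqref{eq:late} it ends with $\hat{h}_{j+1}\leq\frac{1}{2}(\log\hat{h}_{j}+13)\leq\log\hat{h}_{j}$. So there are at most $\log^{*}H$ late rounds, and at most $\lambda$ rounds in all. Each round multiplies $k_{j}h_{j}$ by at most $2^{11}$, which gives the last bound.
\end{proof}

\end{document}
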